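\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
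\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Blow-up of Harmonic Map Flows into Aspherical Surfaces]{Finite-Time Blow-up of Harmonic Map Flows into Aspherical Surfaces via Twisted Filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
If the target has no harmonic $2$-spheres, every stationary harmonic map on a $3$-manifold is smooth. We prove that the harmonic map flow can nevertheless blow up. Every conformal class on a closed surface of non-positive Euler characteristic contains a metric that admits a quasi-harmonic $3$-sphere. From any closed $3$-manifold, some smooth null-homotopic map into this surface develops a singularity in finite time. These properties hold on a $C^0$-open set of metrics. The same surfaces admit harmonic $3$-spheres, so Lin's codimension-four bound for stationary harmonic maps is attained by two-dimensional targets.
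\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $\cM$ be a Riemannian $n$-manifold and $\cN\subset\R^d$ a closed Riemannian manifold with second fundamental form $A_{\cN}$. We consider the harmonic map flow
\begin{equation}
\pa_tu-\Delta u=A_{\cN}(u)(\na u,\na u),\qquad u(\cdot,0)=u_0\in C^\infty(\cM,\cN).\label{flow}
\end{equation}
For closed $\cM$, the theorem of Eells and Sampson \cite{ES64} gives a global smooth solution whenever $\cN$ is non-positively curved. For other targets the gradient may become unbounded in finite time \cite{CG89,CD90,CDY92}. A basic problem is to determine which features of $\cN$ are responsible for this. Blow-up analysis leads to two candidates.

\begin{defn}
A harmonic $k$-sphere is a non-constant smooth harmonic map $\Ss^k\to\cN$. A quasi-harmonic $k$-sphere is a non-constant smooth critical point $\phi:\R^k\to\cN$ of $\int|\na\phi|^2e^{-|y|^2/4}\ud y$ for which this integral is finite.
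\end{defn}

For a quasi-harmonic sphere $\phi$, the map $\phi(x/\sqrt{-t})$ is a self-similar solution of the flow.

\subsection{Previous results on harmonic and quasi-harmonic spheres}
In the elliptic theory, harmonic spheres are the only obstruction to regularity. This is due to Schoen and Uhlenbeck \cite{SU82} for minimizers and to Lin \cite{Lin99} for stationary maps. In particular, if $\cN$ has no harmonic $2$-spheres, then the singular set of a stationary map has dimension at most $n-4$, and it is empty for $n=3$. Under the same hypothesis, flows from closed surfaces stay smooth \cite{Str85}.

For flows with $n\geq3$, Lin and Wang \cite{LW99} obtained global regularity by excluding both harmonic $k$-spheres for $2\leq k\leq n-1$ and quasi-harmonic $k$-spheres for $3\leq k\leq n$. Recently, Fu, Wang, Wu and Zhang \cite{FWWZ25} proved that every time slice of the singular set of a suitable solution is rectifiable. For targets without harmonic or quasi-harmonic $2$-spheres, they also bounded $\na u(\cdot,t)$ locally in $L^{3,\infty}$, uniformly in time. This estimate allows singularities of spatial codimension three, which the elliptic theory forbids for the same targets.

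It is therefore natural to ask whether such singularities exist.
\begin{quote}
\emph{Can the harmonic map flow from a $3$-manifold blow up if the target has no harmonic $2$-spheres?}
\end{quote}
The simplest such targets are surfaces with $\chi(\cN)\leq0$, equipped with any metric. Quasi-harmonic spheres have been ruled out under various convexity assumptions on the target or its universal cover \cite{DL92,LiW09,LZ10,LS16}. The known examples, due to Fan \cite{Fan99} and Gastel \cite{Gas02}, take values in spheres; see \cite{Wit26} for perturbed spheres. In every example of blow-up that we know, the target contains a harmonic $2$-sphere.

\subsection{Main results, difficulties and strategies}
We answer the question affirmatively, already for two-dimensional targets.

\begin{thm}\label{Main}
Let $\cN$ be a closed connected surface with $\chi(\cN)\leq0$. There is a set $\cG$ of smooth metrics on $\cN$, open in the $C^0$ topology and meeting every conformal class, such that the following properties hold for each $g\in\cG$.
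\begin{enumerate}
\item $(\cN,g)$ admits a quasi-harmonic $3$-sphere $\phi$. The flow $U(x,t)=\phi(x/\sqrt{-t})$ extends smoothly to $t=0$ away from $x=0$, and $U(\cdot,0)$ is non-constant and homogeneous of degree zero.
\item For every closed Riemannian $3$-manifold $\cM$ and every $x_0\in\cM$, there is a null-homotopic $u_0\in C^\infty(\cM,\cN)$ for which the solution of \eqref{flow} blows up at a finite time $T$. The only singular point at time $T$ is $x_0$, and the parabolic rescalings at $(x_0,T)$ converge to $U$.
\end{enumerate}
\end{thm}

Since $\cG$ is open, it contains real-analytic metrics. For instance, the flow from a flat $3$-torus to an analytic $2$-torus can blow up. Thus, for $n=3$, the hypothesis on quasi-harmonic spheres in \cite{LW99} cannot be removed. Adding variables on which the solution does not depend gives blow-up in every dimension $n\geq3$, with exactly the borderline behavior allowed by the estimate of \cite{FWWZ25}.

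\begin{cor}\label{Sharp}
For $g\in\cG$ and $n\geq3$, there is a smooth harmonic map flow $u:\R^n\times(-\infty,0)\to(\cN,g)$ of locally bounded energy whose singular set at $t=0$ is an $(n-3)$-plane, and $\|\na u(\cdot,t)\|_{L^3(B_1)}\to\infty$ as $t\uparrow0$.
\end{cor}

The second main theorem is the static counterpart. It shows that Lin's dimension bound cannot be improved for surfaces.

\begin{thm}\label{Static}
For each $g\in\cG$, the surface $(\cN,g)$ admits a harmonic $3$-sphere. Consequently, for every $n\geq4$ there is a stationary harmonic map $\R^n\to(\cN,g)$ whose singular set is an $(n-4)$-plane.
\end{thm}

\begin{rem}
Because of Theorem \ref{Static}, our examples do not decide whether a closed target with no harmonic spheres of any dimension can admit a quasi-harmonic sphere.
\end{rem}

\subsubsection{Challenges for the construction}
There are two main obstacles.

\emph{1. Absence of topology.} The universal cover of $\cN$ is contractible. Hence there is no homotopy class that can force a singularity, as it does in \cite{CD90}. Any obstruction to smooth decay has to be energetic.

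\emph{2. Instability of almost-bubbles.} A round bulb attached to $\cN$ by a thin neck supports maps that look like bubbles, and these can be arranged along a closed filament in $\R^3$. However, the map winds around the neck outside the filament. The resulting logarithmic energy makes the core of the filament expand, so the energy does not stay concentrated.

\subsubsection{Our strategies}
We twist a large number $m$ of filaments around a circle. When the neck is very thin, each cross-section of a low-energy map is close to a complex polynomial of degree $m$. The energy then reduces to an action on loops of polynomials. The braiding forces every core to rotate along its filament, which makes thick cores expensive. We show that this produces a barrier for the action, and then a barrier for a scale-invariant Gaussian energy. By Struwe's monotonicity formula, a smooth flow can never cross this barrier. The same formula shows that it cannot stay behind the barrier for all time.

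Several ingredients have precedents. Deriving blow-up from the monotonicity formula goes back to \cite{CD90}, and the supremum of Gaussian energies is the analogue of the entropy in \cite{CM12}. The reduction to holomorphic maps is the adiabatic approximation for lumps \cite{War85}. The expansion of the logarithmic energy follows the Ginzburg--Landau theory of vortices \cite{BBH94} and of nearly parallel or helical filaments \cite{CJ17,DPMR22}. Transferring a local minimum through a $\Gamma$-limit is the method of \cite{KS89}. Lemma \ref{Polygon} is a quantitative logarithmic version of the minimality of the rotating polygon among choreographies \cite{BT04}. Finally, Proposition \ref{Transplant} is analogous to results for Ricci flow \cite{Sto22} and mean curvature flow \cite{LZ24}.

Section \ref{Prelim} collects known results and introduces the model target. Section \ref{Loops} establishes the barrier for loops of polynomials. In Section \ref{Trap} we deduce the main trapping lemma from a lower and an upper energy bound, which are proved in Sections \ref{Lower} and \ref{Upper}. Section \ref{Self} treats self-similar solutions, and Section \ref{Proofs} contains the proofs of the main theorems.

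\subsection{Notations and conventions}
\begin{itemize}
\item We write $\T=\R/\Z$, $\widehat\CC=\CC\cup\{\infty\}$ and $\na^\perp=(\pa_2,-\pa_1)$. The ball of radius $r$ centered at the origin is $B_r$.
\item The constants $c,C>0$ may vary between occurrences. In Sections \ref{BarrierStatement}--\ref{BarrierProof} they depend only on the function $\varrho$ fixed in Section \ref{Model}. In Sections \ref{Trap}--\ref{Upper} they are independent of $\va$ and of the maps considered.
\end{itemize}

\section{Preliminaries}\label{Prelim}

\subsection{Monotonicity formula and partial regularity}
For a map $u$ on $\R^3$, set
\[
\Psi(u,x_0,r):=\frac{\sqrt e}{4\pi r}\int_{\R^3}|\na u|^2e^{-|x-x_0|^2/2r^2}\ud x.
\]

\begin{prop}[\cite{Str88}]\label{Struwe}
Let $u$ be a smooth harmonic map flow on $\R^3\times[T_0,T)$ whose energy in $B_R$ grows at most polynomially in $R$, locally uniformly in time.
\begin{enumerate}
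\item The function $\Psi(u(t),x_0,\sqrt{2(t_0-t)})$ is non-increasing for $t<\min\{t_0,T\}$. Its derivative is
\[
-\frac{c}{\sqrt{t_0-t}}\int_{\R^3}\Big|\pa_tu-\frac{(x-x_0)\cdot\na u}{2(t_0-t)}\Big|^2e^{-|x-x_0|^2/4(t_0-t)}\ud x.
\]
\item Assume $\Psi(u(t),x,r)\leq\Lambda_0$ for all $t,x,r$. There are $\va_0,c,C>0$, depending only on $\Lambda_0$ and $\cN$, such that $\Psi(u(T-r^2),x_0,\sqrt2r)<\va_0$ implies $|\na u|\leq C/r$ in $B_{cr}(x_0)\times[T-c^2r^2,T)$.
\end{enumerate}
\end{prop}

The limit as $t\uparrow T$ of the function in (1), with $t_0=T$, is called the density at $(x_0,T)$.

\subsection{Compactness and blow-ups}
A surface with $\chi(\cN)\leq0$ has no harmonic $2$-spheres. Indeed, such a map is weakly conformal, so it lifts to a holomorphic or antiholomorphic function on $\Ss^2$. Moreover, no target has quasi-harmonic $2$-spheres, since the domain variation generated by $y$ gives $\int_{\R^2}|y|^2|\na\phi|^2e^{-|y|^2/4}\ud y=0$.

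\begin{prop}\label{Known}
Assume that $\cN$ has no harmonic $2$-spheres.
\begin{enumerate}
\item \textup{(\cite[Theorems A and D]{Lin99})} Every stationary harmonic map from a Riemannian $3$-manifold to $\cN$ is smooth.
\item \textup{(\cite{LW99}; see also \cite[Proposition 2.12]{FWWZ25})} Let $u_i$ be smooth harmonic map flows on an open subset of $\R^3\times\R$, with $\na u_i$ bounded in $L^2_{\rm loc}$. Along a subsequence, $u_i$ and $\na u_i$ converge strongly in $L^2_{\rm loc}$, and $\pa_tu_i$ converges weakly in $L^2_{\rm loc}$.
\end{enumerate}
\end{prop}

\begin{cor}\label{Tangent}
Let $\cN$ have no harmonic $2$-spheres and let $u$ be as in Proposition \ref{Struwe}, with $\Psi\leq\Lambda_0$. If the density at $(x_0,T)$ is positive, then some sequence of rescalings $u(x_0+r_ix,T+r_i^2t)$, $r_i\to0$, converges to $\phi(x/\sqrt{-t})$, where $\phi$ is a quasi-harmonic $3$-sphere. The limit also satisfies $\Psi\leq\Lambda_0$.
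\end{cor}

\begin{proof}
Proposition \ref{Known}(2) provides a limit on $\R^3\times(-\infty,0)$, which is self-similar by Proposition \ref{Struwe}(1). The bound on $\Psi$ at large radii controls the tails of the Gaussian integrals. Hence $\phi$ has finite and positive Gaussian energy. The equation and the identity for domain variations both pass to the limit. They say that $\phi$ is a stationary harmonic map on $(\R^3,e^{-|y|^2/2}|\mathrm dy|^2)$, so $\phi$ is smooth by Proposition \ref{Known}(1).
\end{proof}

\subsection{The model target}\label{Model}
Fix a radial function $0\leq\varrho\in C_0^\infty(B_1)$ on $\CC$ with $\int\varrho=1$, and let $\varrho_2=\int|w|^2\varrho$. For $\delta\in(0,\frac1{100})$, consider the smooth metric
\[
g_0:=\big(\varrho(w)+\delta(1+|w|^2)^{-2}\big)|\mathrm dw|^2
\]
on $\widehat\CC$. Let $\omega$ be its area form and $A=1+\pi\delta$ its area. Set
\[
\Phi(w):=\frac1{2\pi}\int\log|w-w'|\ud\omega(w'),\qquad\alpha:=*\mathrm d\Phi=\frac{\omega(B_{|w|})}{2\pi}\ud\arg w,
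\]
so that $\mathrm d\alpha=\omega$. Let $D$ be the closed disc obtained by adding a circle at infinity to $\CC$, with coordinates $(h,\vartheta)=(1/|w|,\arg w)$ near $\pa D=\{h=0\}$. For $h<1$,
\begin{equation}
g_0=\frac{\delta(\mathrm dh^2+h^2\mathrm d\vartheta^2)}{(1+h^2)^2},\qquad\alpha=\Big(\frac A{2\pi}-\frac{\delta h^2}{2(1+h^2)}\Big)\mathrm d\vartheta.\label{nearinfty}
\end{equation}
Thus, for every $\va>0$,
\[
g_\va:=g_0+\va^2\alpha\otimes\alpha
\]
is a smooth metric on $D$. It describes a sphere with a hole of circumference $\va A$. A map $u$ into $D$ induces a map $v$ into $\widehat\CC$ by collapsing $\pa D$, and
\begin{equation}
|\mathrm du|_{g_\va}^2=|\mathrm dv|_{g_0}^2+\va^2|u^*\alpha|^2,\qquad\mathrm d(u^*\alpha)=v^*\omega.\label{split}
\end{equation}
Since $D$ is diffeomorphic to a convex set, $H^1$ maps into $D$ can be mollified, and \eqref{split} holds for them as well. Derivatives of maps into $\widehat\CC$ are always measured with $g_0$.

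\section{Loops of polynomials}\label{Loops}

\subsection{The reduced action}
Let $m$ be a large even integer and put
\[
\nu:=\frac{mA}{2\pi},\qquad\beta:=\frac{(m-1)A^2}{8\pi}.
\]
Consider pairs $(Q,\kappa)$, where $Q$ is a monic polynomial of degree $m$ and $\kappa\in\CC$. When $\kappa\neq0$ we identify the pair with $P=Q/\kappa$. To each pair we associate the measure $\mu$ of mass $mA$ on $\CC$ given by
\[
\int f\ud\mu:=\int_\CC\ \sum_{Q(\zeta)=\kappa w}f(\zeta)\ud\omega(w),
\]
with roots counted by multiplicity. If $\kappa\neq0$, then $\mu=P^*\omega$.

\begin{lem}\label{Potential}
The measure $\mu$ depends weakly continuously on $(Q,\kappa)$, and it determines $Q$ and $|\kappa|$. If $\kappa\neq0$, then
\begin{equation}
\frac12\int_{B_r}|P^*\alpha|^2=\pi\nu^2\log r+c_0-\frac{\beta m}{m-1}\log|\kappa|^2+o(1)\quad\text{as }r\to\infty,\label{renorm}
\end{equation}
where $c_0=-\frac m2\int\Phi\ud\omega$. The error is uniform on bounded sets of pairs.
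\end{lem}

\begin{proof}
Continuity follows from dominated convergence. The logarithmic potential of $\mu$ is $N=\frac1{2\pi}\int\log|Q-\kappa w|\ud\omega(w)$. It equals $\Phi\circ P+\frac A{2\pi}\log|\kappa|$ if $\kappa\neq0$, and $\frac A{2\pi}\log|Q|$ otherwise. As $\Phi$ is strictly increasing in $|w|$, the infimum of $N$ determines $|\kappa|$. Then $N$ determines $|Q|$, and hence $Q$.

Next, $|P^*\alpha|=|\na N|$ and $\int_{B_r}|\na N|^2=\int_{\pa B_r}N\pa_rN-\int_{B_r}N\ud\mu$. Uniformly on bounded sets of pairs, $N=\nu\log|\zeta|+O(|\zeta|^{-1})$ with the corresponding derivative bound, and the density of $\mu$ is $O(|\zeta|^{-2m-2})$ at infinity. Since $\int N\ud\mu=m\int\Phi\ud\omega+\frac{mA^2}{2\pi}\log|\kappa|$, we obtain \eqref{renorm}.
\end{proof}

A \emph{loop} $P$ is a continuous family of pairs $(Q_s,\kappa(s))$, $s\in\T$, with associated measures $\mu_s$. We give the space of loops the uniform topology. A \emph{translate} of $P$ is obtained by replacing $Q_s(\zeta)$ with $Q_s(\zeta-\zeta_0)$ for a fixed $\zeta_0$.

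\begin{defn}[Admissible loops]\label{Admissible}
A loop is admissible if it has the following properties.
\begin{enumerate}
\item[(A1)] $\kappa\neq0$ a.e., the map $P(\zeta,s)=Q_s(\zeta)/\kappa(s)$ is in $H^1_{\rm loc}(\CC\times\T,\widehat\CC)$, and $K(P):=\iint|\pa_sP|^2\ud\zeta\ud s<\infty$.
\item[(A2)] The function $s\mapsto\int f\ud\mu_s$ is in $H^1(\T)$ for every $f\in C_0^\infty(\CC)$.
\item[(A3)] Either $\kappa$ vanishes somewhere, or it has winding number zero.
\end{enumerate}
The action of an admissible loop is
\[
S(P):=K(P)-\frac m{m-1}\int_0^1\log|\kappa|^2\ud s.
\]
\end{defn}

\subsection{Braided loops}\label{BarrierStatement}
The action is unbounded below, as constant loops with large $|\kappa|$ show. We now describe a region in which it has a barrier. Let $\sigma_0\in(0,\frac12)$ be a small constant independent of $m$.

\begin{defn}[Braided loops]
A loop is braided if it has the following properties.
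\begin{enumerate}
\item[(B1)] $|Q_s(\zeta)|>|\kappa(s)|$ whenever $Q_s'(\zeta)=0$. In particular, the roots of $Q_s$ are simple.
\item[(B2)] The monodromy of the roots is an $m$-cycle. Thus $Q_t(\zeta)=\prod_{k=0}^{m-1}(\zeta-a(t+k))$ for a continuous $a:\R/m\Z\to\CC$.
\item[(B3)] If $\Theta(t)$, $t\in\R$, is a continuous logarithm of $Q_t'(a(t))$, then
\[
\sigma(t):=\Theta(t+1)-\Theta(t)-2\pi i
\]
satisfies $|\sigma(t)|<\sigma_0$ for all $t$.
\end{enumerate}
For such a loop we set $\lambda(t):=\kappa(t)/Q_t'(a(t))$.
\end{defn}

The curve $a$ gives the positions of the filaments, and $\lambda$ gives the size and phase of their cores. Being braided is an open condition, and it depends only on $Q$ and $|\kappa|$.

Let $a^*(t)=\frac m{2\pi}e^{2\pi it/m}$. Denote by $\cK$ the set of loops that can be written as $Q_t=\prod_k(\zeta-a(t+k))$, $\kappa(t)=\lambda(t)Q_t'(a(t))$, where $a=e^{i\theta}a^*+b$, $\theta\in\R$, and $b,\lambda\in H^1(\R/m\Z)$ satisfy
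\[
\int_0^mb\ud t=0,\qquad\|b'\|_{L^2(0,m)}\leq m^{-1/5},\qquad\|\lambda\|_{L^\infty}\leq m^{-1/5},\qquad\|\lambda'\|_{L^2(0,m)}\leq m.
\]
This set is compact by the Arzel\`a--Ascoli theorem.

\begin{prop}[Barrier for the action]\label{Barrier}
One can choose $\sigma_0$, $m$, $\delta$ and $S_*\in\R$ so that the following properties hold.
\begin{enumerate}
\item Every loop in $\cK$ is braided.
\item Every admissible braided loop with $S(P)\leq S_*$ is a translate of a loop in $\cK$.
\item There is a smooth admissible loop $P^0\in\cK$, even in $\zeta$, such that $\kappa$ has no zeros and $S(P^0)<S_*$.
\end{enumerate}
\end{prop}

\subsection{Preparations for the proof of Proposition \ref{Barrier}}
For a function $a$ on $\R/m\Z$ and $1\leq k\leq m-1$, write $a_k(t)=a(t+k)-a(t)$ and $[k]=\min\{k,m-k\}$. Define
\[
S_1(a):=\int_0^m\Big(|a'|^2-\frac1{m-1}\sum_{k=1}^{m-1}\log|a_k|^2\Big)\ud t,\qquad S_2(\lambda):=\int_0^m\Big(\varrho_2|\lambda'|^2-\frac{\log|\lambda|^2}{m-1}\Big)\ud t.
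\]

\begin{lem}\label{Splitting}
For an admissible braided loop, $a,\lambda\in H^1(\R/m\Z)$ and $S(P)\geq S_1(a)+S_2(\lambda)$.
\end{lem}

\begin{proof}
On the open set $\{\kappa\neq0\}$, the coefficients of $P$ are locally in $H^1$ by (A1) and Cauchy's formula. By (B1), $P(\cdot,t)$ has an inverse branch
\[
\zeta(w,t)=a(t)+\lambda(t)w+O(w^2),
\]
holomorphic for $|w|\leq1$. Differentiating $P(\zeta(w,t),t)=w$ and changing variables, we get
\begin{equation}
K(P)\geq\int_0^m\!\int_{B_1}|\pa_t\zeta(w,t)|^2\varrho(w)\ud w\ud t\geq\int_0^m\big(|a'|^2+\varrho_2|\lambda'|^2\big)\ud t.\label{kinetic}
\end{equation}
The first inequality only discards the part of $g_0$ containing $\delta$. The second uses the orthogonality of the powers of $w$. The derivatives here are taken on $\{\kappa\neq0\}$.

A continuous function that vanishes on a closed set, and has an $L^2$ weak derivative on its complement, belongs to $H^1$. This applies to $\lambda$. Near a zero $t_0$ of $\kappa$, it also applies to $a(t)-A^{-1}\int f\ud\mu_t$, where $f\in C_0^\infty(\CC)$ equals $\zeta$ near $a(t_0)$ and vanishes near the other roots. By (A2), $a\in H^1$. Finally, $|\kappa|=|\lambda|\prod_k|a_k|$, which gives the inequality for $S$.
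\end{proof}

\begin{lem}\label{Polygon}
For $a\in H^1(\R/m\Z)$, we have $\Delta_1:=S_1(a)-S_1(a^*)\geq0$. Moreover, $a$ or $\bar a$ has the form $\zeta_0+e^{i\theta}a^*+b$, where $b$ has mean zero and $\|b'\|_{L^2(0,m)}^2\leq C\Delta_1$.
\end{lem}

\begin{proof}
Write $a=\frac m{2\pi}\sum_l\hat a_le^{2\pi ilt/m}$ and $x_k=|a_k|/|a_k^*|$. Parseval's identity on $\Z/m\Z$ gives
\[
\sum_{k=1}^{m-1}\frac{\sin^2(\pi lk/m)}{\sin^2(\pi k/m)}=l(m-l)\quad\text{for }0\leq l\leq m.
\]
Hence this sum is at most $|l|(m-1)$ for every $l\in\Z$, and
\begin{equation}
\frac1{m-1}\sum_k\int_0^mx_k^2\ud t\leq m\sum_l|l||\hat a_l|^2.\label{chords}
\end{equation}
Since $\int_0^m|a'|^2=m\sum l^2|\hat a_l|^2$ and $x^2-1-\log x^2\geq(x-1)^2$, it follows that
\[
\Delta_1\geq m\sum_l(l^2-|l|)|\hat a_l|^2+\frac1{m-1}\sum_k\int_0^m(x_k-1)^2\ud t.
\]
In particular, $m\sum_{|l|\geq2}l^2|\hat a_l|^2\leq2\Delta_1$. Let $p\geq p'$ be the moduli of $\hat a_1$ and $\hat a_{-1}$, in decreasing order. Applying \eqref{chords} to the modes $|l|\geq2$ and using the triangle inequality, we obtain
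\[
\frac m{2\pi}\int_0^{2\pi}\big(|p+p'e^{i\theta}|-1\big)^2\ud\theta\leq4\Delta_1.
\]
Now $\big||p+p'e^{i\theta}|-|p-p'e^{i\theta}|\big|\geq p'|\cos\theta|$ and $\big||p+p'e^{i\theta}|-p\big|\leq p'$. Therefore $m(p'^2+(p-1)^2)\leq C\Delta_1$, which proves the lemma.
\end{proof}

\begin{lem}\label{Holonomy}
Let $a=\zeta_0+e^{i\theta}a^*+b$ with $\eta:=\|b'\|_{L^2(0,m)}\leq\frac14$. Then $|a_k|\geq[k]/\pi$, and the function $\sigma$ in \textup{(B3)} satisfies
\[
\sup|\sigma|\leq C(m^{-1/2}+\eta\log m),\qquad\frac1m\sum_{j=0}^{m-1}|\sigma(j)|\leq Cm^{-1/2}\log m.
\]
\end{lem}

\begin{proof}
We may take $\zeta_0=\theta=0$. Since $|a_k^*|\geq2[k]/\pi$ and $|b_k|\leq\eta[k]^{1/2}$, the quotient $z_k=b_k/a_k^*$ satisfies $|z_k|\leq\frac12[k]^{-1/2}$. This gives the first assertion. Up to a constant,
\[
\Theta(t)=2\pi i\Big(1-\frac1m\Big)t+\sum_k\log(1+z_k(t)),\qquad\text{and}\qquad z_k'=\frac{b_k'}{a_k^*}-\frac{2\pi i}mz_k.
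\]
With $\eta(t)=\|b'\|_{L^2(t,t+1)}$, we deduce that
\[
|\sigma(t)|\leq Cm^{-1/2}+C\sum_k\frac{\eta(t)+\eta(t+k)}{[k]}.
\]
Both estimates follow, because $\eta(t)\leq\eta$ and $\sum_{j=0}^{m-1}\eta(j)\leq\eta\sqrt m$.
\end{proof}

To treat the cores, let $c_*$ be the infimum of $\int_0^1|y'|^2\cdot\exp(-\int_0^1\log|y|^2)$ over smooth curves $y:\T\to\CC\setminus\{0\}$ with winding number $-1$.

\begin{lem}\label{Core}
We have $c_*\geq1$. For an admissible braided loop with finite action and $j\in\Z$, the number $X_j:=\int_j^{j+1}|\lambda'|^2$ satisfies
\[
\sup_{[j,j+1]}|\lambda|^2\leq CX_j,\qquad\int_j^{j+1}\log|\lambda|^2\ud t\leq\log\frac{X_j}{c_*}+C|\sigma(j)|.
\]
\end{lem}

\begin{proof}
Let $y\in H^1(\T)$ have either a zero or winding number $-1$. The convex hull of its image contains $0$, so $\sup|y|\leq\|y'\|_{L^2}$. In particular, $c_*\geq1$. We also have
\[
\|y'\|_{L^2}^2\geq c_*\exp\int_0^1\log|y|^2.
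\]
If $y$ has no zero, this follows by smoothing. If, say, $y(0)=0$, follow the curve $|y|+\tau$ on $[0,1]$ by the curve $\tau e^{-2\pi i(s-1)/\tau}$ on $[1,1+\tau]$, rescale the parameter, and let $\tau\to0$.

Now take $y(s)=\lambda(j+s)e^{\sigma(j)s}$ for $0\leq s\leq1$. Since $\lambda=\kappa e^{-\Theta}$, we have $y(1)=y(0)$. By (A3), $y$ has a zero or winding number $-1$. Moreover,
\[
X_j^{1/2}\geq e^{-|\sigma(j)|}\|y'-\sigma(j)y\|_{L^2}\geq e^{-|\sigma(j)|}(1-|\sigma(j)|)\|y'\|_{L^2}.
\]
The two inequalities for $y$ now give those for $\lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{Barrier}}\label{BarrierProof}
Set
\[
S_2^*:=\frac m{m-1}\log\big(e(m-1)\varrho_2c_*\big),\qquad S_*:=S_1(a^*)+S_2^*+m^{-1/2}\log m.
\]

\emph{Step 1. Proof of property (1).} For large $m$, Lemma \ref{Holonomy} gives (B2) and (B3). Let $r=(\log m)^{-2}$. The discs of radius $r$ around the roots of $Q_t$ are disjoint. On the boundary of the disc around $a(t)$,
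\[
|Q_t|\geq r|Q_t'(a(t))|\prod_k\Big(1-\frac{\pi r}{[k]}\Big)\geq\frac r2|Q_t'(a(t))|>|\kappa(t)|.
\]
By Rouch\'e's theorem, $Q_t-\kappa(t)w$ has $m$ distinct roots whenever $|w|\leq1$. This is (B1).

\emph{Step 2. Proof of property (2).} Let $G(x)=x-1-\log x\geq0$ and
\[
\Delta_2:=\frac1{m-1}\sum_{j=0}^{m-1}G\big((m-1)\varrho_2X_j\big).
\]
Lemma \ref{Core} gives $S_2(\lambda)\geq S_2^*+\Delta_2-\frac Cm\sum_j|\sigma(j)|$. By Lemma \ref{Splitting},
\begin{equation}
\Delta_1+\Delta_2\leq m^{-1/2}\log m+\frac Cm\sum_{j=0}^{m-1}|\sigma(j)|.\label{deficit}
\end{equation}
The last term is at most $C\sigma_0$. Fix $\sigma_0$ so small that, for all large $m$, Lemma \ref{Polygon} yields $\|b'\|_{L^2}\leq\frac14$. The alternative involving $\bar a$ is impossible, because Lemma \ref{Holonomy} would then make some $\sigma(j)$ close to $-4\pi i$. Thus Lemma \ref{Holonomy} applies to $a$, and \eqref{deficit} improves to
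\[
\Delta_1+\Delta_2\leq Cm^{-1/2}\log m.
\]
Since $G(x)\geq\frac x2-1$, we have $X_j\leq C(\Delta_2+m^{-1})$. By Lemmas \ref{Polygon} and \ref{Core}, each of $\|b'\|_{L^2}^2$, $X_j$ and $\sup|\lambda|^2$ is at most $Cm^{-1/2}\log m$. For large $m$, a translate of $P$ therefore lies in $\cK$.

\emph{Step 3. Proof of property (3).} Choose a smooth $y:\T\to\CC\setminus\{0\}$ with winding number $-1$ such that
\[
\varrho_2\|y'\|_{L^2}^2=\frac1{m-1},\qquad\int_0^1\log|y|^2\geq\log\frac{\|y'\|_{L^2}^2}{c_*}-\frac1m.
\]
Then $\sup|y|\leq Cm^{-1/2}$. Define $P^0$ by
\[
Q_s(\zeta)=\zeta^m-\Big(\frac m{2\pi}\Big)^me^{2\pi is},\qquad\kappa(s)=2\pi\Big(\frac m{2\pi}\Big)^me^{2\pi is}y(s).
\]
The winding number of $\kappa$ is zero, $a=a^*$, and $\lambda(t)=e^{2\pi it/m}y(t)$. Hence $P^0\in\cK$ for large $m$. The inverse branch is $\zeta(w,t)=a^*(t)(1+2\pi wy(t))^{1/m}$, so
\[
e^{-2\pi it/m}\pa_t\zeta-i=wy'+O\big(|y|/m+|y||y'|\big)\quad\text{for }|w|\leq1.
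\]
The left-hand side is holomorphic in $w$ and vanishes at $w=0$, so it is orthogonal to constants. Thus the middle term of \eqref{kinetic} equals $m+m\varrho_2\|y'\|_{L^2}^2+O(m^{-1/2})$.

The remaining part of $K(P^0)$ is $\delta$ times an integral independent of $\delta$. This integral is finite, since the Euclidean modulus of $\pa_sP^0$ is bounded by a multiple of $1+|P^0|$. We first fix $m$ large and then $\delta$ small. Then $P^0$ is admissible and
\[
S(P^0)\leq S_1(a^*)+S_2^*+Cm^{-1/2}<S_*.
\]
This completes the proof. \qed

From now on, $m$, $\delta$, $S_*$ and $P^0$ are fixed.

\section{Main trapping lemma}\label{Trap}

\subsection{Symmetric maps}
For small $\va>0$, set
\[
q:=\lceil\exp(\va^{-1/2})\rceil,\qquad\ell:=\frac{2\pi\va\sqrt{2\beta}}q,\qquad\Lambda:=\log\frac1\ell.
\]
Then $\va^2\Lambda^2\to0$, and $\ell$ is smaller than every power of $\va$. We treat two domains at once. In each case we use coordinates $(\xi,\varphi)$, where $\varphi$ is an angle and $\xi$ lies in a planar domain $H$.

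\begin{itemize}
\item \emph{Euclidean case.} A point of $\R^3$ is $(\rho e^{i\varphi},z)$, with $1+\xi=\rho+iz$ and $H=\{\rho>0\}$. Set $W=\rho e^{(1-\rho^2-z^2)/2}$ and $\widetilde W=W/\rho^2$. A map is \emph{symmetric} if it is invariant under $\varphi\mapsto\varphi+2\pi/q$.
\item \emph{Spherical case.} A point of $\Ss^3\subset\CC^2$ is $(\rho e^{i\varphi},\frac{4\xi}{4+|\xi|^2})$, with $\rho=\frac{4-|\xi|^2}{4+|\xi|^2}$ and $H=B_2$. Set $W=\rho$ and $\widetilde W=16\rho^{-1}(4+|\xi|^2)^{-2}$. A map is \emph{symmetric} if it is invariant under both $\varphi\mapsto\varphi+2\pi/q$ and $\xi\mapsto-\xi$.
\end{itemize}

In both cases $W(0)=\widetilde W(0)=1$. With $s=q\varphi/2\pi\in\T$, the energy of a symmetric map $u$ into $(D,g_\va)$ is
\[
E_\va(u):=\frac12\int_\T\int_H\Big(W|\na_\xi u|^2+\frac{q^2}{4\pi^2}\widetilde W|\pa_su|^2\Big)\ud\xi\ud s.
\]
It equals $\Psi(u,0,1)$ in the Euclidean case and $\frac1{4\pi}\int_{\Ss^3}|\na u|^2$ in the spherical case. In the Euclidean case, for $p=r+iz_0$ with $r>0$, we write $u^p(x)=u(rx+z_0e_3)$. Then $E_\va(u^p)=\Psi(u,z_0e_3,r)$.

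The filaments are described in the variable $\zeta=\xi/\ell$. Write
\[
u^*\alpha=j_1\ud\zeta_1+j_2\ud\zeta_2+j_0\ud s,\qquad j=(j_1,j_2),\qquad J=\pa_1j_2-\pa_2j_1.
\]
By \eqref{split}, $J$ is the Jacobian of $v(\cdot,s)$. Hence $|J|\leq\frac12|\na_\zeta v|^2$, and $J=\frac12|\na_\zeta v|^2$ exactly where the Cauchy--Riemann equations hold.

\subsection{The energy away from the filaments}
The next lemma provides an almost optimal phase $\theta$ outside the filaments, together with a dual function $\psi$ for lower bounds.

\begin{lem}\label{Far}
For every $\tau>0$ there are smooth functions $\theta:H\setminus\{0\}\to\R/2\pi\Z$ and $\psi:H\setminus\{0\}\to\R$ with the following properties.
\begin{enumerate}
\item Near $0$, $\theta=\arg\xi$ and $\psi+\log|\xi|$ is constant. The function $\psi$ vanishes outside a compact subset of $H$.
\item The function $e^{im\theta}$ defines a smooth symmetric map on the complement of the circle $\{\xi=0\}$. In the Euclidean case it is constant outside a ball.
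\item There are constants with $c_+\leq c_-+\tau$ such that, as $r\to0$,
\begin{align*}
\frac12\int_{H\setminus B_r}W|\na\theta|^2&=\pi\log\frac1r+c_++o(1),\\
2\pi\psi(r)-\frac12\int_{H\setminus B_r}\frac{|\na\psi|^2}W&=\pi\log\frac1r+c_-+o(1).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
First choose $\theta_0,\psi_0$ satisfying (1) and (2). For $\psi_0$, take a radial cut-off of $-\log|\xi|$. In the spherical case take $\theta_0=\arg\xi$. In the Euclidean case take the argument of $|x|^2-1+2iz\chi(|x|)$, where $\chi\in C_0^\infty(0,\infty)$ equals $1$ near $1$, and modify it near $\xi=0$.

For any pair satisfying (1) and (2), the constants $c_\pm$ exist because $W=1+O(|\xi|)$. Since $\int_{H\setminus B_r}\na\theta\cdot\na^\perp\psi=2\pi\psi(r)$ for small $r$,
\[
c_+-c_-=\frac12\int_HW\big|\na\theta-W^{-1}\na^\perp\psi\big|^2.
\]
It therefore suffices to show that the fields $\na\theta_1+W^{-1}\na^\perp\psi_1$, with $\theta_1,\psi_1\in C_0^\infty(H\setminus\{0\})$, are dense in $L^2(W\ud\xi)$. A point has zero capacity, so we may allow $\theta_1,\psi_1\in C_0^\infty(H)$.

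A field orthogonal to all $W^{-1}\na^\perp\psi_1$ is curl-free, so it equals $\na f$ with $\int W|\na f|^2<\infty$. The weight vanishes linearly on $\pa H$ and decays rapidly at infinity. Logarithmic cut-offs thus give $\chi_k\in C_0^\infty(H)$ with $0\leq\chi_k\leq1$, $\chi_k\to1$ and $\int W|\na\chi_k|^2\to0$. Truncating $f$, multiplying by $\chi_k$ and mollifying, we approximate $\na f$ by fields $\na\theta_1$. This proves density. In the spherical case we replace the corrections $\theta_1,\psi_1$ by their even parts, which does not increase $c_+-c_-$.
\end{proof}

In each case, fix $\theta$ and $\psi$ with $\nu^2(c_+-c_-)<\beta(S_*-S(P^0))$, and define the energy level
\begin{equation}
\cE_\va:=mA+\va^2\big(\pi\nu^2\Lambda+c_0+\nu^2c_-+\beta S_*\big).\label{level}
\end{equation}

\subsection{The trapping region}
The proofs of the next two propositions are given in Sections \ref{Lower} and \ref{Upper}.

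\begin{prop}[Lower bound]\label{LowerProp}
Let $f_0\in C_0^\infty(\CC)$ with $0\leq f_0\leq1$. There is a compact set $\cC$ of loops with the following property. Suppose that $\va\to0$ along a sequence and that $u_\va$ are symmetric $H^1_{\rm loc}$ maps into $D$ with
\[
E_\va(u_\va)\leq\cE_\va,\qquad\iint f_0J_\va\ud\zeta\ud s\geq\Big(m-\frac1{16}\Big)A.
\]
Then there is an admissible loop $P\in\cC$ with $S(P)\leq S_*$ such that a subsequence of $J_\va$ converges in $L^1_{\rm loc}(\CC\times\T)$ to the density of $\mu_s\ud s$.
\end{prop}

\begin{prop}[Upper bound]\label{UpperProp}
For small $\va$, there is a smooth symmetric map $u_\va^0$ into $D$ such that $u_\va^0=P^0$ for $|\zeta|\leq\va^{-1/4}$ and $E_\va(u_\va^0)<\cE_\va$. In the Euclidean case, $u_\va^0$ is constant outside a ball and $\sup_pE_\va((u_\va^0)^p)<\cE_\va$.
\end{prop}

Since $\cK$ is compact, we can choose $f_0$ with $\iint f_0\ud\mu_s\ud s>(m-\frac1{16})A$ on $\cK$. Let $\cC$ be given by Proposition \ref{LowerProp}, and let $\cC'$ be the compact set of loops in $\cC$ that are not braided. By Proposition \ref{Barrier}(1) and Lemma \ref{Potential}, a loop in $\cK$ and a loop in $\cC'$ never have the same measures $\mu_s$. By compactness of $\cK\times\cC'$, there are $f_1,\dots,f_k\in C_0^\infty(\CC\times\T)$ such that the map
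\[
\Xi(P):=\Big(\iint f_i\ud\mu_s\ud s\Big)_{i=0}^k\in\R^{k+1}
\]
satisfies $\Xi(\cK)\cap\Xi(\cC')=\emptyset$. Choose an open set $\cO\supset\Xi(\cK)$ such that $\ol\cO\cap\Xi(\cC')=\emptyset$ and the zeroth coordinate exceeds $(m-\frac1{16})A$ on $\ol\cO$. For a symmetric map $u$ into $D$, set
\[
\Xi_\va(u):=\Big(\iint f_iJ\ud\zeta\ud s\Big)_{i=0}^k=\Big(\iint j\cdot\na^\perp f_i\ud\zeta\ud s\Big)_{i=0}^k.
\]
The second expression shows that $\Xi_\va$ is continuous under weak $H^1_{\rm loc}$ convergence.

\begin{lem}[Main trapping]\label{Trapping}
For all sufficiently small $\va$, we have $\Xi_\va(u_\va^0)\in\cO$. Moreover, if $u$ is a symmetric $H^1_{\rm loc}$ map into $D$ with $E_\va(u)\leq\cE_\va$ and $\Xi_\va(u)\in\ol\cO$, then the following properties hold.
\begin{enumerate}
\item $E_\va(u)\geq1$.
\item In the Euclidean case, $\Xi_\va(u^p)\in\cO$ for some $p$.
\item In the spherical case, $\Xi_\va(u)\in\cO$.
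\end{enumerate}
\end{lem}

\begin{proof}[Proof assuming Propositions \ref{LowerProp} and \ref{UpperProp}]
For small $\va$, we have $\Xi_\va(u_\va^0)=\Xi(P^0)\in\cO$ and $E_\va(u)\geq\frac12\iint f_0J\geq1$.

Suppose that (2) or (3) fails for maps $u_\va$ with $\va\to0$, and let $P$ be given by Proposition \ref{LowerProp}. Since $\Xi(P)\in\ol\cO$, the loop $P$ is braided. By Proposition \ref{Barrier}(2), there is $\zeta_0$ with $P(\zeta_0+\cdot,\cdot)\in\cK$.

In the Euclidean case take $p=1+\ell\zeta_0$. The Jacobian of $u_\va^p$ is $r^2J_\va(\zeta_0+r\zeta,s)$, where $r=\operatorname{Re}p\to1$. Hence $\Xi_\va(u_\va^p)$ converges to a point of $\Xi(\cK)\subset\cO$, a contradiction.

In the spherical case each $\mu_s$ is even, so each $Q_s$ is even and its roots have sum zero. Thus $\zeta_0=0$ and $\Xi_\va(u_\va)\to\Xi(P)\in\cO$, again a contradiction.
\end{proof}

\section{The proof of Proposition \ref{LowerProp}}\label{Lower}

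Only the energy over the compact set $\supp\psi\subset H$ will be used. After a mollification that changes this energy by $o(\va^2)$ and $J_\va$ by $o(1)$ in $L^1$, we may assume that the maps are smooth there. We work in the variable $\zeta$ and omit the index $\va$ when convenient. Put $L=\ell^{-1/2}$ and
\[
e_s(r):=\frac12\int_{B_r}|\na v(\cdot,s)|^2,\qquad F_s(r):=\int_{B_r}J(\cdot,s),\qquad K:=\int_\T\int_{B_L}\big(|\pa_sv|^2+\va^2j_0^2\big).
\]
Let $I(\Omega)=\frac12\int_\T\int_\Omega W|j|^2$. Let $\Sigma$ be the support of $\psi$ in the variable $\zeta$, and $Y=\frac12\int_\T\int_{\Sigma\setminus B_L}W|\na v|^2$. On $B_L$, both weights equal $1+O(\sqrt\ell)$. Since $q^2\ell^2/8\pi^2=\beta\va^2$, we obtain from \eqref{split} that
\begin{equation}
\int_\T e_s(L)\ud s+Y+\va^2\big(\beta K+I(\Sigma)\big)\leq\cE_\va+o(\va^2)=mA+O(\va^2\Lambda).\label{budget}
\end{equation}

\emph{Step 1. Concentration on every slice.} Let $Z_i=\pa_sj_i-\pa_ij_0=v^*\omega(\pa_s,\pa_i)$ for $i=1,2$. Then
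\begin{equation}
\pa_sJ=\pa_1Z_2-\pa_2Z_1,\qquad|Z|\leq|\pa_sv||\na v|,\qquad\int_\T\int_{B_L}|Z|\leq C\sqrt K.\label{transport}
\end{equation}
If $0\leq f\leq\tilde f\leq1$ vanish outside $B_r$, then $|J|\leq\frac12|\na v|^2$ implies
\begin{equation}
\int\tilde fJ(\cdot,s)\geq2\int fJ(\cdot,s)-e_s(r).\label{enlarge}
\end{equation}
Let $R=R_1(1+\sqrt K)$, with $R_1$ a large constant. By \eqref{budget}, $R\leq C/\va$, so $R/L$ is smaller than every power of $\va$. Take a cut-off function $f$ supported in $B_R$, with $f=1$ on $B_{R/2}\supset\supp f_0$ and $|\na f|\leq4/R$. By \eqref{enlarge} and \eqref{budget}, the average in $s$ of $\int fJ$ is at least $(m-\frac18)A-o(1)$. By \eqref{transport}, its oscillation is at most $C/R_1$. Fixing $R_1$ and using \eqref{enlarge} again, we get, for every $s$ and $R\leq r\leq L$,
\begin{equation}
\int fJ(\cdot,s)\geq\Big(m-\frac16\Big)A,\qquad F_s(r)\geq\Big(2m-\frac13\Big)A-e_s(r).\label{flux}
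\end{equation}

The isoperimetric inequality on $(\widehat\CC,g_0)$ gives
\begin{equation}
\dist(F_s(r),A\Z)\leq C\Big(\int_{\pa B_r}|\na v|\Big)^2\leq Cre_s'(r).\label{iso}
\end{equation}
If $e_s(r)<mA$, then $(m-\frac13)A<F_s(r)\leq e_s(r)$ by \eqref{flux}. Hence \eqref{iso} yields $mA-e_s(r)\leq Cre_s'(r)$. Integrating from $R$, we find a constant $\gamma>0$ such that
\begin{equation}
e_s(r)\geq mA-A(R/r)^\gamma\quad\text{for }R\leq r\leq L.\label{tail}
\end{equation}
Set $t_s=e_s(L)-mA+A(2R/L)^\gamma$. Then $t_s\geq e_s(L)-e_s(L/2)\geq0$, and \eqref{budget} gives
\begin{equation}
\int_\T t_s\ud s+Y\leq C\va^2\Lambda.\label{excess}
\end{equation}
Choose $r\in(L/2,L)$ with $re_s'(r)\leq2t_s$. By \eqref{flux} and \eqref{iso}, $F_s(r)$ is at least $(m-\frac13)A-t_s$ and lies within $Ct_s$ of $A\Z$. Thus $F_s(r)\geq mA-Ct_s$, and the same bound follows for $F_s(L)$. Since $e_s-F_s$ is non-decreasing,
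\begin{equation}
0\leq e_s(r)-F_s(r)\leq Ct_s\quad\text{for all }r\leq L.\label{dbar}
\end{equation}

\emph{Step 2. The logarithmic energy.} Fix $r\in[R,L]$. Let $\psi_r(\zeta)$ equal $\psi(\ell\zeta)$ outside $B_r$ and the constant $\psi(\ell r)$ inside $B_r$. By Lemma \ref{Far}(1),
\[
\int_{B_L}\psi_rJ(\cdot,s)=\psi(\ell L)F_s(L)+\int_r^LF_s(r')\frac{\mathrm dr'}{r'}.
\]
Outside $B_L$ we have $|\psi_r|\leq C\Lambda$. Combining \eqref{tail}, \eqref{excess} and \eqref{dbar}, we obtain
\[
\iint\psi_rJ\geq2\pi\nu\psi(\ell r)-C(R/r)^\gamma-C\va^2\Lambda^2.
\]
Now integrate the inequality $\frac12W|j|^2\geq\nu j\cdot\na^\perp\psi_r-\frac{\nu^2}{2W}|\na\psi_r|^2$ over $(\Sigma\setminus B_r)\times\T$. Since $\int j\cdot\na^\perp\psi_r=\int\psi_rJ$, Lemma \ref{Far}(3) gives
\[
I(\Sigma\setminus B_r)\geq\nu^2(\pi\Lambda-\pi\log r+c_-)-C(R/r)^\gamma-o(1).
\]
By \eqref{tail}, $e_s(L)\geq mA-o(\va^2)$. Inserting these bounds into \eqref{budget}, we arrive at
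\begin{equation}
\beta K+I(B_r)-\pi\nu^2\log r\leq c_0+\beta S_*+C(R/r)^\gamma+o(1),\label{inner}
\end{equation}
uniformly for $r\in[R,L]$. The choice $r=R=R_1(1+\sqrt K)$ shows that $K+R\leq C_0$ for small $\va$, with $C_0$ independent of the sequence. Consequently, $I(B_r)$ is bounded for each fixed $r$.

\emph{Step 3. The limit is a loop of polynomials.} Pass to a subsequence such that $K$ converges and $v_\va\rightharpoonup v$ in $H^1_{\rm loc}(\CC\times\T,\widehat\CC)$. We may also assume that, for a.e. $s$, $t_s\to0$ and $v_\va(\cdot,s)\to v(\cdot,s)$ in $L^2_{\rm loc}$. By Fatou's lemma, for a.e. $s$ the quantity $\liminf\int_{B_r}|j_\va(\cdot,s)|^2$ is finite for every $r$.

Fix such $s$ and $r$, and take a further subsequence that realizes the lower limit. By \eqref{split}, $u_\va(\cdot,s)$ is bounded in $H^1(B_r,D)$ for the fixed metric $g_1$. Its weak limit $u$ is a lift of $v(\cdot,s)$, and $j_\va(\cdot,s)\rightharpoonup u^*\alpha$ in $L^2(B_r)$. Taking the curl, we see that $J_\va(\cdot,s)$ converges in distributions to the Jacobian of $v(\cdot,s)$. By \eqref{dbar}, so does $\frac12|\na v_\va(\cdot,s)|^2$.

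Lower semicontinuity now shows that $v(\cdot,s)$ satisfies the Cauchy--Riemann equations. It is then locally energy minimizing, hence smooth and holomorphic. By \eqref{tail} and $t_s\to0$, its total energy is $mA$, so it is a rational map of degree $m$. It has no pole in $\CC$, because by \eqref{nearinfty} the form $u^*\alpha$ would not be square integrable there. Thus $v(\cdot,s)$ is a polynomial $P_s=Q_s/\kappa(s)$ of degree $m$. Fatou's lemma also gives
\begin{equation}
\frac12\int_\T\int_{B_r}|P_s^*\alpha|^2\leq\liminf_{\va\to0}I(B_r).\label{fatou}
\end{equation}

By \eqref{budget} no energy is lost, so $\na v_\va\to\na v$ strongly in $L^2_{\rm loc}(\CC\times\T)$. Hence $J_\va$ converges in $L^1_{\rm loc}$ to the density of $\mu_s\ud s$, and \eqref{transport} and \eqref{flux} pass to the limit. We obtain
\begin{equation}
\Big\|\frac{\mathrm d}{\mathrm ds}\int f\ud\mu_s\Big\|_{L^2(\T)}\leq C\|\na f\|_{L^\infty}\ \text{ for }f\in C_0^\infty(\CC),\qquad\mu_s(B_{C_0})\geq\Big(m-\frac16\Big)A\ \text{ a.e.}\label{limitmu}
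\end{equation}
By the second inequality, all roots of $Q_s-\kappa(s)w$ lie in $B_{C_0}$, except for a set of $w$ of $\omega$-measure at most $A/6$. This holds in particular for two values of $w\in B_1$ at distance at least $c$. Therefore $Q_s$ and $\kappa(s)$ are uniformly bounded.

On a fixed large annulus we then have $|P_s|\geq1$, and $\kappa(s)$ is the average of $\zeta^m/P_s$ over this annulus. Since $K\leq C_0$, it follows that $\|\kappa\|_{H^1(\T)}\leq C$. By Lemma \ref{Potential} and compactness, $Q$ is a uniformly continuous function of $\mu$ on bounded sets of pairs. Hence \eqref{limitmu} gives a modulus of continuity for $s\mapsto Q_s$ that is independent of the sequence. After a change on a null set, $P$ is a loop in a fixed compact set $\cC$, and it satisfies (A1) and (A2).

\emph{Step 4. The winding condition.} Let $\Gamma_\va(\zeta)=\int_\T j_0(\zeta,s)\ud s$. Then $\na\Gamma_\va=-\int_\T Z\ud s$, so $\int_{B_L}|\na\Gamma_\va|\leq C$. Also $\va^2\int_{B_L}\Gamma_\va^2\leq K$, so the average of $\Gamma_\va$ over $B_L$ tends to zero. The scale-invariant Sobolev--Poincar\'e inequality yields
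\begin{equation}
\big|\{\zeta\in B_L:|\Gamma_\va(\zeta)|\geq A/2\}\big|\leq C_1.\label{circ}
\end{equation}

Suppose that $\kappa$ has no zeros and has winding number $k\neq0$. For large $r$ and $\zeta\in B_{2r}\setminus B_r$, the curve $s\mapsto P_s(\zeta)$ lies in $\{2r<|w|<\infty\}$ and winds $-k$ times around $0$. Outside a set of $\zeta$ of area at most $C_0$, we have $\|\pa_sv_\va(\zeta,\cdot)\|_{L^2(\T)}\leq1$. By interpolation, $\sup_s\dist(v_\va(\zeta,s),P_s(\zeta))\to0$ in measure on the annulus.

Thus, outside a set of area $C_0+o(1)$, the curve $v_\va(\zeta,\cdot)$ has length at most $1$, lies in $\{r<|w|<\infty\}$, and winds $-k$ times. For these $\zeta$, \eqref{nearinfty} gives $|\Gamma_\va(\zeta)+kA|\leq C/r$. For large $r$ this contradicts \eqref{circ}. Hence (A3) holds.

\emph{Step 5. Conclusion.} By lower semicontinuity, $K(P)\leq\lim K$. Let $\va\to0$ in \eqref{inner} and use \eqref{fatou}. Then let $r\to\infty$ and use \eqref{renorm}. The result is $c_0+\beta S(P)\leq c_0+\beta S_*$, as required. \qed

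\section{The proof of Proposition \ref{UpperProp}}\label{Upper}

\emph{Step 1. Construction.} Since $\kappa$ has winding number zero, for large $|\zeta|$ we can write $\arg P^0=m\arg\zeta+\tau(\zeta,s)$. Here $\tau$ is real-valued and periodic in $s$, with $|\tau|+|\pa_s\tau|\leq C$ and $|\na\tau|\leq C|\zeta|^{-m-1}$. Let $\chi(\zeta)$ be a radial cut-off function with
\[
\chi=1\text{ on }B_{\va^{-1/4}},\qquad\chi=0\text{ outside }B_{\va^{-1/2}},\qquad|\na\chi|\leq\frac C{|\zeta|\log(1/\va)}.
\]
Set $u_\va^0=P^0$ for $|\zeta|\leq\va^{-1/4}$. Elsewhere, define $u_\va^0$ in the coordinates of \eqref{nearinfty} by
\[
h=\chi/|P^0|,\qquad\vartheta=m\theta(\xi)+\chi\tau.
\]
By Lemma \ref{Far}, this map is smooth and symmetric. In the Euclidean case it is constant outside a ball.

\emph{Step 2. The energy.} On the annulus $\va^{-1/4}<|\zeta|<\va^{-1/2}$ we have $|\zeta||\na v|+|\pa_sv|\leq C|\zeta|^{-m}$. Beyond it, $v=\infty$ and $j_0=0$. As $m>4$ and $j_0$ is bounded,
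\[
\frac12\iint|\na v|^2=mA+o(\va^2),\qquad\iint\big(|\pa_sv|^2+\va^2j_0^2\big)=K(P^0)+o(1).
\]
On the annulus,
\[
j=\Big(\frac A{2\pi}+O(|\zeta|^{-2m})\Big)\big(m\na\arg\zeta+\na(\chi\tau)\big).
\]
The two gradients are orthogonal in $L^2$ on each circle, and $\int|\na(\chi\tau)|^2\to0$. So the annulus contributes $\pi\nu^2\log\va^{-1/4}+o(1)$ to $\frac12\iint W|j|^2$. We use \eqref{renorm} inside the annulus and Lemma \ref{Far}(3) outside it. Adding the contributions,
\[
E_\va(u_\va^0)=mA+\va^2\big(\pi\nu^2\Lambda+c_0+\nu^2c_++\beta S(P^0)+o(1)\big)\leq\cE_\va-c\va^2,
\]
by the choice of $\theta$ and $\psi$.

\emph{Step 3. Other centers and scales.} In the Euclidean case, let $\mathfrak m_\va$ be the measure on $H$ with density $\frac12\int_\T|\na_xu_\va^0|^2\ud s$ with respect to $\mathrm d\rho\ud z$. For $p=r+iz_0$,
\[
E_\va((u_\va^0)^p)=\int W_p\ud\mathfrak m_\va,\qquad W_p:=\frac\rho r\exp\Big(\frac12-\frac{\rho^2+(z-z_0)^2}{2r^2}\Big)\leq1.
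\]
The measure $\mathfrak m_\va$ has mass $mA+o(1)$ and uniformly bounded support. For $|\xi|\geq\sqrt\ell$, its density is at most $C\va^2|\xi|^{-2}$. Hence $\int|\xi|\ud\mathfrak m_\va\leq C\va^2$.

The value of $W_p$ at $\xi=0$ has a non-degenerate maximum at $p=1$. For $p$ in a fixed small neighborhood of $1$, it follows that $W_p-W_1\leq-c|p-1|^2+C|p-1||\xi|$ on the support of $\mathfrak m_\va$. Therefore
\[
E_\va((u_\va^0)^p)-E_\va(u_\va^0)\leq-c|p-1|^2+C\va^2|p-1|\leq C\va^4.
\]
For all other $p$, we have $W_p\leq1-c$ on a fixed neighborhood of $\xi=0$, so $E_\va((u_\va^0)^p)\leq(1-c)mA+o(1)$. Together with Step 2, this proves the proposition. \qed

\section{Self-similar solutions}\label{Self}

Throughout this section, $\cN$ is a closed surface with $\chi(\cN)\leq0$ and an arbitrary smooth metric.

\subsection{From blow-up to a quasi-harmonic sphere}

\begin{prop}\label{Shrinker}
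Let $u_0\in C^\infty(\R^3,\cN)$ be constant outside a ball, and suppose that its flow blows up at a time $T<\infty$. Then $\cN$ admits a quasi-harmonic $3$-sphere with the properties in Theorem \ref{Main}(1).
\end{prop}

\begin{proof}
The quantities $\Psi(u_0,x,r)$ are uniformly bounded, and $\Psi(u_0,x,\sqrt{2T})\to0$ as $|x|\to\infty$. By Proposition \ref{Struwe}, $\Psi$ stays bounded along the flow and $\na u$ stays bounded outside a ball. If every point $(x_0,T)$ had density zero, $\na u$ would be bounded everywhere. So some point has positive density, and Corollary \ref{Tangent} gives $\phi$ and $U$.

Let $x_1\neq0$ and $U_i(x,t)=U(x_1+r_ix,r_i^2t)$ with $r_i\to0$. Since $x\cdot\na U+2t\pa_tU=0$,
\[
x_1\cdot\na U_i=-r_i(x\cdot\na U_i+2t\pa_tU_i)\to0\quad\text{in }L^2_{\rm loc}(\R^3\times(-\infty,0)).
\]
If $U$ had positive density at $(x_1,0)$, Corollary \ref{Tangent} would give a quasi-harmonic $3$-sphere invariant in the direction $x_1$. This is a quasi-harmonic $2$-sphere, which cannot exist. By Proposition \ref{Struwe}(2) and interior estimates, $U$ extends smoothly to $t=0$ for $x\neq0$. By scaling, $U(\cdot,0)$ is homogeneous of degree zero.

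Suppose that $U(\cdot,0)$ is a constant $y_0$. The bounded function $V=U-y_0$ satisfies $|\pa_tV-\Delta V|\leq C|\na V|$ on $(\R^3\setminus B_1)\times[-1,0]$ and vanishes at $t=0$. By the backward uniqueness theorem of \cite{ESS03}, any such function vanishes identically. Then the harmonic map $\phi$ is constant on an open set, hence constant by unique continuation. This is a contradiction.
\end{proof}

\subsection{Realization on closed manifolds}

\begin{prop}\label{Transplant}
If $\cN$ admits a quasi-harmonic $3$-sphere as in Theorem \ref{Main}(1), then the conclusion of Theorem \ref{Main}(2) holds.
\end{prop}

\begin{proof}
Identify the universal cover of $\cN$ with $\R^2$. For lifted maps, the flow is
\begin{equation}
\mathcal F(u):=\pa_tu-\Delta u-\Gamma(u)(\na u,\na u)=0,\label{lifted}
\end{equation}
where $\Gamma$ denotes the Christoffel symbols. Let $d=(|x|^2-t)^{1/2}$, where on $\cM$ we interpret $|x|$ as the distance to $x_0$. The lift of $U$ is self-similar and smooth on the compact set $\{d=1,\,t\leq0\}$. Hence it is bounded, and $|\na^kU|\leq C_kd^{-k}$.

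For $\gamma\in(0,1)$, let $\mathcal Y=d^{\gamma-2}C^{0,1/2}$ and $\mathcal Z=d^\gamma C^{2,1/2}$ be the weighted parabolic H\"older spaces. Their local norms are taken in scale-invariant form on backward cylinders of radius comparable to $d$, intersected with the domain.

\emph{Step 1. The linearization $\cL_0$ at $U$ has a bounded right inverse $\mathcal R:\mathcal Y\to\mathcal Z$ on $\R^3\times(-\infty,0)$.} In the variables $y=x/\sqrt{-t}$ and $\tau=-\log(-t)$, the equation $\cL_0w=f$ with $\|f\|_{\mathcal Y}\leq1$ becomes
\[
\pa_\tau w-\mathcal Jw=\hat f,\qquad|\hat f|\leq Ce^{-\gamma\tau/2}(1+|y|)^{\gamma-2}.
\]
Here $\mathcal J$ is the Jacobi operator of $\phi$. Its curvature term is $O((1+|y|)^{-2})$, so $\mathcal J$ is self-adjoint with compact resolvent on the Gaussian space $L^2_G$ of sections of $\phi^*T\cN$. Fix $\gamma$ such that $-\gamma/2$ is not an eigenvalue. Integrate the modes below $-\gamma/2$ from $\tau=-\infty$ and the other modes from $\tau=+\infty$. This gives a solution, linear in $f$, with $\|w(\tau)\|_{L^2_G}\leq Ce^{-\gamma\tau/2}$. By interior estimates, $|w|\leq C(R)e^{-\gamma\tau/2}$ on each ball $B_R$.

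For $|y|\geq R$, Kato's inequality gives
\[
\Big(\pa_\tau-\Delta+\frac y2\cdot\na-\frac C{|y|^2}\Big)|w|\leq|\hat f|.
\]
Applied to $\bar w=e^{-\gamma\tau/2}(|y|^\gamma-|y|^{\gamma-1})$, the same operator gives $e^{-\gamma\tau/2}(\frac12|y|^{\gamma-1}+O(|y|^{\gamma-2}))$. For large $R$ and $C'$, the function $\tilde w=(|w|-C'\bar w)_+$ is thus a subsolution outside $B_R$ that vanishes on $\pa B_R$. The first Gaussian Dirichlet eigenvalue of $\R^3\setminus B_R$ tends to infinity with $R$. Hence $e^\tau\|\tilde w(\tau)\|_{L^2_G}$ is non-increasing for large $R$. It tends to zero as $\tau\to-\infty$, so $\tilde w=0$. This proves $|w|\leq Cd^\gamma$, and Schauder estimates give $\|w\|_{\mathcal Z}\leq C$.

\emph{Step 2. A right inverse on $\cM\times[-t_0,0)$.} Use normal coordinates at $x_0$, and let $\chi_r$ be a cut-off function equal to $1$ on $B_r$ and supported in $B_{2r}$. Fix a small $r_0$, and let $\cL$ be the linearization of $\mathcal F$ at $\chi_{r_0}U$ on $\cM$. Take $r\ll r_0$ and $t_0\leq r^2$.

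Given $f\in\mathcal Y$, extend $\chi_rf$ to $t<-t_0$ by freezing it at $t=-t_0$ and cutting off over a time interval of length $d(x,-t_0)^2$. Call the extension $\tilde f$, and put $w_1=\chi_{2r}\mathcal R\tilde f$. Then $f-\cL w_1=f_1+f_2$, where $f_1=(\cL_0-\cL)w_1$ and
\[
\|f_1\|_{\mathcal Y}\leq Cr^2\|f\|_{\mathcal Y},\qquad\|f_2\|_{\mathcal Y}\leq C\|f\|_{\mathcal Y},\qquad f_2=0\text{ on }B_r.
\]
The constants do not depend on $r$ or $t_0$. Solve $(\pa_t-\Delta)w_2=f_2$ on $\cM$ with $w_2(\cdot,-t_0)=0$. Its $C^{2,1/2}$ norm is at most $C(r)\|f\|_{\mathcal Y}$. Hence the $C^{0,1/2}$ norms of $w_2$ and $\na w_2$ are $o(1)\|f\|_{\mathcal Y}$ as $t_0\to0$. Therefore $w=w_1+(1-\chi_{r/2})w_2$ satisfies
\[
\|\cL w-f\|_{\mathcal Y}\leq(Cr^2+o(1))\|f\|_{\mathcal Y}.
\]
Fixing $r$ small and summing a Neumann series, we obtain a right inverse of $\cL$ that is bounded uniformly as $t_0\to0$.

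\emph{Step 3. The nonlinear problem.} The metric of $\cM$ is Euclidean up to $O(|x|^2)$. Hence $f=\mathcal F(\chi_{r_0}U)$ is bounded together with its scale-invariant derivatives. Set
\[
\ol U:=\chi_{r_0}U-(1-\chi_{r'})\int_{-t_0}^tf\ud t'.
\]
For fixed $r'$, we have $\|\mathcal F(\ol U)\|_{\mathcal Y}\leq C(r')^{2-\gamma}+o(1)$ as $t_0\to0$. Also, the linearization at $\ol U$ differs from $\cL$ by $o(1)$ in operator norm. The quadratic remainder of $\mathcal F(\ol U+w)$ is of order $d^{-2}|w|^2+|\na w|^2$. Since $\gamma>0$, it is a Lipschitz map into $\mathcal Y$, with constant $O(\eta)$, on the ball of radius $\eta\leq1$ in $\mathcal Z$.

Choosing $r'$ and then $t_0$ small, we obtain a solution $u=\ol U+w$ of \eqref{lifted} from the contraction principle. It is smooth for $t>-t_0$, and up to $t=0$ away from $x_0$. Near $x_0$ it satisfies $|u-U|+d|\na(u-U)|\leq Cd^\gamma$. Thus its rescalings at $(x_0,0)$ converge to $U$, and its gradient blows up there. Finally, let $u_0$ be the projection of $u(\cdot,-t_0/2)$ to $\cN$. It is null-homotopic because it lifts to $\R^2$.
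\end{proof}

\section{Proof of main theorems}\label{Proofs}

\subsection{Choice of the metrics}
Fix $\va$ so small that Proposition \ref{UpperProp} and Lemma \ref{Trapping} hold in both the Euclidean and the spherical case. Choose $\tau>0$ such that the strict inequalities in Proposition \ref{UpperProp} remain true when their left-hand sides are multiplied by $(1+\tau)^4$. Let $\cG$ be the set of smooth metrics $g$ on $\cN$ for which there are maps
\[
\iota:(D,g_\va)\to(\cN,g),\qquad\Pi:(\cN,g)\to(D,g_\va),\qquad\Pi\circ\iota=\mathrm{id},
\]
with $\iota$ smooth and both Lipschitz constants less than $1+\tau$. This set is open in the $C^0$ topology.

We check that it meets any given conformal class. Extend $g_\va$ to a slightly larger disc. By uniformization, a neighborhood of $D$ embeds conformally in an isothermal chart of $\cN$. Let $\iota$ be this embedding, and choose $g$ in the class so that $\iota$ is isometric near $D$. On a thin collar of $D$, the normal projection onto $D$ has differential of norm at most $1+\tau/2$. Since $D$ is diffeomorphic to a convex set, this projection extends to a Lipschitz retraction $\Pi:\cN\to D$. Now multiply $g$ by a function that is at least $1$, equals $1$ on $D$, and is sufficiently large outside the collar. The resulting metric lies in $\cG$.

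\subsection{Proof of Theorem \ref{Main}}
Let $g\in\cG$, and let $u$ be the flow on $\R^3$ with initial map $u_0=\iota\circ u_\va^0$. It exists on a maximal interval $[0,T)$, with bounded gradient on compact subintervals. By uniqueness, $u(t)$ is symmetric. In view of Propositions \ref{Shrinker} and \ref{Transplant}, it suffices to prove that $T<\infty$.

For $p=r+iz_0$ and $t<T$, Proposition \ref{Struwe}(1) and the choice of $\tau$ give
\begin{equation}
E_\va(\Pi\circ u(t)^p)\leq(1+\tau)^2\Psi\big(u_0,z_0e_3,\sqrt{r^2+2t}\big)\leq\cE_\va.\label{stay}
\end{equation}
Consider the set
\[
\mathcal I:=\{t\in[0,T):\Xi_\va(\Pi\circ u(t)^p)\in\cO\text{ for some }p\}.
\]
It contains $0$, and it is open by the continuity of $\Xi_\va$.

If $t\in\mathcal I$ with parameter $p$, the left-hand side of \eqref{stay} is at least $1$ by Lemma \ref{Trapping}(1). Since $\na u_0$ has compact support, \eqref{stay} then forces
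\begin{equation}
r+|z_0|+t\leq C(u_0).\label{bounded}
\end{equation}
The same left-hand side is at most $Cr^2\sup|\na u(t)|^2$. So $r$ is bounded below as long as $t$ stays in a compact subset of $[0,T)$.

Now let $t_i\in\mathcal I$ converge to $t<T$. A subsequence of the corresponding parameters converges to some $p$ with $r>0$, and $\Xi_\va(\Pi\circ u(t)^p)\in\ol\cO$. By \eqref{stay} and Lemma \ref{Trapping}(2), $t\in\mathcal I$. Thus $\mathcal I$ is also closed, and $\mathcal I=[0,T)$. By \eqref{bounded}, $T<\infty$. \qed

\begin{proof}[Proof of Corollary \ref{Sharp}]
Take $u(x,t)=U(x',t)$ with $x'=(x_1,x_2,x_3)$. Since $|\na u|\leq C/|x'|$, the energy is locally bounded. The function $|\na U(\cdot,0)|$ is homogeneous of degree $-1$ and not identically zero. Hence the singular set at $t=0$ is $\{x'=0\}$, and $\na u(\cdot,0)\notin L^3(B_1)$. Fatou's lemma gives the last assertion.
\end{proof}

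\subsection{Proof of Theorem \ref{Static}}
Let $g\in\cG$. Minimize $\int_{\Ss^3}|\na u|^2$ among symmetric maps $u\in H^1(\Ss^3,\cN)$ with $\Xi_\va(\Pi\circ u)\in\ol\cO$. This class is weakly closed and contains $\iota\circ u_\va^0$. Hence a minimizer $\phi$ exists, and
\[
E_\va(\Pi\circ\phi)\leq(1+\tau)^4E_\va(u_\va^0)\leq\cE_\va.
\]
By Lemma \ref{Trapping}, $\phi$ is non-constant and $\Xi_\va(\Pi\circ\phi)$ lies in the open set $\cO$. Therefore $\phi$ is critical for all target and domain variations that preserve the symmetry. The first variation at $\phi$ is unchanged when a variation field is averaged over the finite symmetry group. So $\phi$ is a stationary harmonic map, and it is smooth by Proposition \ref{Known}(1).

Finally, for $n\geq4$ and $x'=(x_1,\dots,x_4)$, the map $\phi(x'/|x'|)$ is harmonic away from the plane $\{x'=0\}$ and discontinuous on it. Its gradient is $O(|x'|^{-1})$. Cutting off at distance $r$ from this plane thus produces errors $O(r)$ in the weak equation and in the identity for domain variations. Letting $r\to0$ shows that the map is stationary on $\R^n$. \qed

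\end{document}
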